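\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title[Stability of the tangent bundle]
{Stability of the tangent bundle through arbitrary geometric transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32Q25; Secondary 14D06, 32G20, 53C07}
\keywords{non-K\"ahler Calabi--Yau manifolds, geometric transitions,
balanced metrics, Hermitian--Yang--Mills metrics, semistable
degenerations, weight spectral sequence}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\dbar}{\bar\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
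\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that the tangent bundle of a small smoothing of a Moishezon
Calabi--Yau threefold with canonical singularities is
Hermitian--Yang--Mills for a balanced metric. This extends the
existence theorem of Collins--Picard--Yau from conifold transitions to
all geometric transitions. We also prove that the non-K\"ahler
Calabi--Yau manifolds of Hashimoto--Sano and of Sano have stable
tangent bundles. Both results come from a gluing theorem for
semistable degenerations with K\"ahler components and arbitrary dual
complex.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

A geometric transition contracts a Calabi--Yau threefold birationally
to a normal space and then smooths that space. The result need not be
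K\"ahler. Reid \cite{reid} proposed that such operations connect all
Calabi--Yau threefolds, and Yau proposed to study the resulting
manifolds by means of the Hull--Strominger system (see
\cite{collins}, \cite{picard}). Two of its three equations ask for a
conformally balanced metric and a Hermitian--Yang--Mills metric. For
conifold transitions, where the singularities are ordinary double
points, Fu--Li--Yau \cite{fly} constructed the former, and
Collins--Picard--Yau \cite{cpy} constructed the latter on the tangent
bundle. Earlier results on stability in this setting are due to
Bozhkov \cite{bozhkov} and Chuan \cite{chuan}. The constructions of
\cite{fly} and \cite{cpy} use the explicit Ricci-flat metrics on the
conifold and on its smoothing. However, Gross's form of Reid's
conjecture allows general geometric transitions (see \cite{gross},
\cite{picard}). Their singularities may be non-isolated and have no
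such models. Our main theorem solves the two equations through all of
these transitions.

A {\em smoothing} of a compact complex space $V$ is a proper flat
morphism $\varphi\colon\mathcal V\to\Delta$ to a disc with
$\varphi^{-1}(0)=V$ such that $V_t:=\varphi^{-1}(t)$ is smooth for
$t\ne0$.

\begin{thm}[Geometric transitions]\label{thm1.1}
Let $V$ be a compact normal Moishezon threefold with canonical
singularities such that $\omega_V\simeq\cO_V$ and $H^1(V,\cO_V)=0$.
Let $\varphi\colon\mathcal V\to\Delta$ be any smoothing of $V$. Then,
for every small $t\neq 0$, there exist a Hermitian metric $\omega_t$
on $V_t$ and a Hermitian metric $H_t$ on $T_{V_t}$ with
\[
d(\omega_t^2)=0\quad\text{and}\quad F_{H_t}\wedge\omega_t^2=0 .
\]
If $V$ is not projective, then $\omega_t$ can be chosen so that
$T_{V_t}$ is stable with respect to it.
\end{thm}

If $\Omega_t$ is a holomorphic volume form on $V_t$, then
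$\|\Omega_t\|_{\omega_t}^{-2}\omega_t$ is conformally balanced. Thus
we get the two equations in their usual form. As far as we know, the
existence of $H_t$ on a non-K\"ahler smoothing was open for
singularities other than ordinary double points. Theorem \ref{thm1.1}
is deduced from the following statement in all dimensions.

\begin{thm}[Canonical singularities]\label{thm1.2}
Let $V$ be a compact normal complex space of dimension $n\ge3$ with
canonical singularities such that $\omega_V\simeq\cO_V$ and
$H^1(V,\cO_V)=H^2(V,\cO_V)=0$. Assume the following.
\begin{itemize}
\item[(a)] There is a resolution $\widetilde V\to V$ by a projective
manifold which is an isomorphism over $U=V\setminus\Sigma$, where
$\Sigma$ is a projective analytic subset of codimension at least two.
\item[(b)] $H^0(U,\Omega^p_U\otimes L)=0$ for $0<p<n$ and every
torsion line bundle $L$ on $U$.
\end{itemize}
Then, for any smoothing of $V$ and every small $t\ne0$, the bundle
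$T_{V_t}$ is stable with respect to a balanced metric on $V_t$.
\end{thm}

Smoothings of normal crossing varieties \cite{kn} give further
non-K\"ahler examples. We use the following terminology.

\begin{defn}\label{def1.3}
A {\em balanced form} on a compact complex $n$-fold is a closed,
strictly positive $(n-1,n-1)$-form. A {\em semistable degeneration} is
a proper morphism $f\colon X\to\Delta$ from a complex manifold, with
connected fibers $X_t$ of dimension $n\ge3$, such that $f$ is smooth
over $\Delta\setminus\{0\}$ and $Y=f^{-1}(0)=\sum Y_i$ is a reduced
simple normal crossing divisor whose components are K\"ahler. Neither
$X$ nor $Y$ is assumed to be K\"ahler. Closed real $(n-1,n-1)$-forms
$\Phi_i$ on the $Y_i$ are said to {\em match} if
$\int_e\Phi_i=\int_e\Phi_j$ for every connected component $e$ of every
$Y_i\cap Y_j$ with $i\neq j$.
\end{defn}

\begin{thm}[Normal crossing singularities]\label{thm1.4}
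Let $f\colon X\to\Delta$ be a semistable degeneration such that every
$Y_i$ is projective and $\omega_Y\simeq\cO_Y$. Assume that $X_t$ is a
simply connected Calabi--Yau manifold for $t\neq0$, that is, $K_{X_t}$
is trivial and $H^p(X_t,\cO_{X_t})=H^0(X_t,\Omega^p_{X_t})=0$ for
$0<p<n$. Assume also that the $Y_i$ carry matching balanced forms,
which is automatic if $Y$ has no triple points. Then, for every small
$t\ne0$, the bundle $T_{X_t}$ is stable with respect to a balanced
metric on $X_t$.
\end{thm}

Hashimoto--Sano \cite{hs} and Sano \cite{sano} constructed, in every
dimension $n\ge3$, simply connected non-K\"ahler Calabi--Yau manifolds
with arbitrarily large $b_2$. Chen \cite{chen} proved that they satisfy
the $\partial\dbar$-lemma. They are smoothings of unions of two
projective manifolds, so we have:

\begin{cor}\label{cor1.5}
The manifolds of Hashimoto--Sano and of Sano, taken close to the
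singular fiber, have stable tangent bundles with respect to suitable
balanced metrics. In particular, their tangent bundles are
Hermitian--Yang--Mills.
\end{cor}

The common source of these results is the next theorem. For a vector
bundle $\cE$ and a balanced form $\Phi$, let $m_r(\cE,\Phi)$ be the
supremum of $\deg_\Phi\cF:=\int c_1(\cF)\wedge\Phi$ over all coherent
subsheaves $\cF\subset\cE$ of rank $r$.

\begin{thm}[Gluing theorem]\label{thm1.6}
Let $f\colon X\to\Delta$ be a semistable degeneration with
$H^0(X_t,\Omega^2_{X_t})=0$ for $t\neq0$, and let $\Phi_i$ be matching
balanced forms on the $Y_i$. Then there exist balanced forms $\Phi_t$
on $X_t$, for all small $t\ne0$, with the following properties.
\begin{itemize}
\item[(i)] For every smooth $2$-form $\xi$ on $X$,
\[
\lim_{t\to0}\int_{X_t}\xi\wedge\Phi_t=\sum_i\int_{Y_i}\xi\wedge\Phi_i .
\]
\item[(ii)] For every holomorphic vector bundle $\cE$ on $X$ and every
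$r$,
\[
\limsup_{t\to0}\,m_r(\cE|_{X_t},\Phi_t)\le\sum_i m_r(\cE|_{Y_i},\Phi_i).
\]
\end{itemize}
\end{thm}

Each component of a triple intersection carries a real number which
obstructs gluing the $\Phi_i$ by smooth forms. We cancel these numbers
by potentials with logarithmic poles. Steenbrink's weight spectral
sequence, which needs only the strata to be K\"ahler, shows that the
cancellation is always possible. The proof of (ii) uses the weakly
holomorphic subbundles of Uhlenbeck--Yau \cite{uy}. For earlier work on
the openness of stability in smooth non-K\"ahler families, see Teleman
\cite{teleman}.

\begin{rem}\label{rem1.7}
We do not treat the anomaly equation. Unlike \cite{cpy}, we do not
describe $H_t$ near the vanishing cycles. When $Y$ has triple points,
we do not know whether matching balanced forms always exist on some
model of the degeneration in Theorem \ref{thm1.4}.
\end{rem}

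The paper is arranged as follows. Section \ref{sec2} collects the
results that we quote and draws two consequences from the weight
spectral sequence. Section \ref{sec3} contains an estimate for $\dbar$
on the nearby fibers. We prove Theorem \ref{thm1.6} in Section
\ref{sec4}, Theorem \ref{thm1.4} in Section \ref{sec5}, and Theorems
\ref{thm1.1} and \ref{thm1.2} in Section \ref{sec6}.

We shrink $\Delta$ whenever it is convenient. Constants denoted by $C$
or implicit in $O(\cdot)$ are independent of $t$. We normalize $d^c$
so that $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\dbar$.

\section{Preliminaries}\label{sec2}

\subsection{Balanced forms and stability}

A balanced form is the $(n-1)$-st power of a unique Hermitian metric,
called a balanced metric \cite{michelsohn}. A stable bundle of degree
zero has a Hermitian metric $H$ with $F_H\wedge\Phi=0$ by the theorem
of Li--Yau \cite{ly}.

Let $\cE$ be a Hermitian holomorphic vector bundle, and let $\Theta$ be
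$\frac{\sqrt{-1}}{2\pi}$ times its curvature. The orthogonal projection
$\pi$ onto a saturated subsheaf $\cF$ is of class $W^{1,2}$, and
\begin{equation}\label{eq-cw}
\deg_\Phi\cF=\int\tr(\pi\Theta)\wedge\Phi-\|\dbar\pi\|^2_\Phi ,
\end{equation}
where $\|\cdot\|_\Phi$ is the suitably normalized $L^2$-norm of the
balanced metric (see \cite{lt}). In particular, $m_r(\cE,\Phi)$ is
finite. We need the converse and two results on projective manifolds.

\begin{thm}[\cite{uy}, \cite{popovici}]\label{thm-uy}
An endomorphism $\pi$ of $\cE$ of class $W^{1,2}$ with
$\pi=\pi^*=\pi^2$ and $(1-\pi)\dbar\pi=0$ is almost everywhere the
orthogonal projection onto a saturated coherent subsheaf.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{cp}}]\label{thm-cp}
Let $D$ be a reduced simple normal crossing divisor on a projective
manifold $M$ such that $K_M+D$ is pseudo-effective. Then $-c_1(\cF)$ is
pseudo-effective for every saturated subsheaf
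$\cF\subset T_M(-\log D)$.
\end{thm}

\begin{thm}[\cite{toma}, \cite{wn}]\label{thm-wn}
Let $M$ be a projective manifold. A linear form on $N^1(M)_\R$ which is
positive on all nonzero pseudo-effective classes is given by
integration against a balanced form.
\end{thm}

\subsection{The weight spectral sequence}

Let $f\colon X\to\Delta$ be a semistable degeneration. We put
$Y_I=\bigcap_{i\in I}Y_i$ and $Y^{(k)}=\coprod_{|I|=k}Y_I$. The space
$X$ retracts onto $Y$.

\begin{thm}[{\cite{steenbrink}, \cite[Chapter 11]{ps}; see also
\cite[Section 2]{chen}}]\label{thm-st}
The cohomology of the nearby fiber carries a mixed Hodge structure
$H^d_{\lim}$, and
\[
\dim\Gr^p_FH^{p+q}_{\lim}
=h^q\bigl(Y,\Omega^p_{X/\Delta}(\log Y)|_Y\bigr)=h^{p,q}(X_t)
\]
for small $t\neq0$. The weight spectral sequence
\[
E_1^{-r,d+r}=\bigoplus_{k\ge\max(0,-r)}
H^{d-r-2k}(Y^{(2k+r+1)})(-r-k)\Rightarrow H^d_{\lim}
\]
degenerates at $E_2$. Its differential $d_1$ is a signed sum of
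restriction and Gysin maps. The shift $N$ which replaces $(r,k)$ by
$(r-2,k+1)$ commutes with $d_1$ up to sign. Its kernel is the first
page of the Mayer--Vietoris spectral sequence of $Y$, which also
degenerates at $E_2$, and the inclusion induces the restriction map
$H^d(Y)\to H^d_{\lim}$.
\end{thm}

\begin{say}\label{say2.5}
Let $\mathcal C$ be the space of families $a=(a_{ijk})$ of locally
constant real functions on the $Y_{ijk}$, alternating in the indices.
For a component $e$ of $Y_{ij}$, we put
\[
(\mathsf{b}a)_{ij}(e)=\sum_{k\neq i,j}\ \sum_{\tau\subset e\cap Y_k}
a_{ijk}(\tau),
\]
where $\tau$ runs through the connected components. Thus $\mathsf b$ is
the boundary operator of the dual complex, adjoint to the \v Cech
coboundary $\delta$. For an alternating family $\psi=(\psi_{ij})$ of
smooth real $(n-2,n-2)$-forms on the $Y_{ij}$, we define
$o(\psi)\in\mathcal C$ by
\[
o(\psi)_{ijk}(\tau)=\int_\tau(\psi_{ij}+\psi_{jk}+\psi_{ki}).
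\]
Let $\mathcal H$ be the finite-dimensional space of such families which
are harmonic for fixed K\"ahler metrics on the $Y_{ij}$.
\end{say}

\begin{lem}\label{lem2.6}
If $h^{2,0}(X_t)=0$, then $\mathcal C=o(\mathcal H)+\ker\mathsf b$.
\end{lem}

\begin{proof}
Let $a\in\mathcal C$ be orthogonal to the right hand side.
Orthogonality to $\ker\mathsf b$ means that $a$ is a coboundary, so
$\delta a=0$. Orthogonality to $o(\mathcal H)$ means that
$\sum_{k,\tau}a_{ijk}(\tau)[\tau]=0$ in $H^2(Y_{ij},\R)$ for all $i,j$.
Hence $a$ lies in the kernel of
\[
d_1\colon E_1^{-2,4}=H^0(Y^{(3)})(-2)\longrightarrow
H^2(Y^{(2)})(-1)\oplus H^0(Y^{(4)})(-2).
\]
Since $E_1^{-3,4}=0$, this kernel is $\Gr^W_4H^2_{\lim}$. It is of type
$(2,2)$, so its dimension is at most $h^{2,0}(X_t)=0$.
\end{proof}

\begin{lem}\label{lem2.7}
Assume that $h^{2,0}(X_t)=h^{0,2}(X_t)=0$, and let $p=1$ or $p=n-1$.
Then every class in $H^{2p}(X_t,\R)$ is the restriction of a class
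$u\in H^{2p}(X,\R)$ such that every $u|_{Y_i}$ is of type $(p,p)$.
\end{lem}

\begin{proof}
By the assumption and Serre duality, $\Gr^q_FH^{2p}_{\lim}=0$ for
$q\ne p$. By complex conjugation, $H^{2p}_{\lim}$ is pure of type
$(p,p)$. So a real class is represented by a real cocycle
$x\in E_1^{0,2p}$ of type $(p,p)$, and $E_2^{2,2p-2}=0$. The map
$N\colon E_1^{-1,2p}\to E_1^{1,2p-2}$ is bijective. Hence $Nx=Nd_1z$
for some $z$, which we may take real and of type $(p,p)$. Then $x-d_1z$
is a cocycle in $\ker N=H^{2p}(Y^{(1)})$, and it lifts to
$H^{2p}(Y,\R)=H^{2p}(X,\R)$.
\end{proof}

\section{On differential forms on the nearby fibers}\label{sec3}

Throughout this section, $f\colon X\to\Delta$ is a semistable
degeneration.

\begin{say}[The logarithmic metric]\label{say3.1}
Let $s_i$ be the canonical section of $\cO_X(Y_i)$. We choose Hermitian
metrics with $\prod|s_i|=|f|$, and a Hermitian metric $\omega_X$ on $X$.
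On $X_t$ we put
\[
y=-\log|t|^2,\qquad b_i=-\frac{\log|s_i|^2}{y},\qquad
\Lambda=\sum_i d\log|s_i|^2\wedge d^c\log|s_i|^2,
\]
and $g=\omega_X+\Lambda$. The $b_i$ are the usual approximate
barycentric coordinates on the dual complex (compare \cite{bj}). We
have $\sum b_i=1$, $b_i\ge-C/y$, and $|dd^cb_i|_{\omega_X}\le C/y$.

We cover $Y$ by finitely many polydiscs in which $f=z_0\cdots z_m$.
There $g$ is uniformly equivalent to the flat metric
\begin{equation}\label{eq-flat}
\sum_{j\le m}|d\log z_j|^2+\sum_{j>m}|dz_j|^2 .
\end{equation}
In the local coordinates $\log z_1,\dots,\log z_m,z_{m+1},\dots,z_n$ of
$X_t$, all derivatives of $g$, and of every fixed smooth form on $X$,
are bounded. So $(X_t,g)$ has uniformly bounded geometry. Moreover,
\begin{equation}\label{eq-vol}
\int_{X_t}\omega_X^{n-k}\wedge\Lambda^k=O(y^k).
\end{equation}
Indeed, the integrand is locally bounded by a sum of products of $n$
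distinct factors $|dz_j|^2$, at most $k$ of which are divided by
$|z_j|^2$. A product containing all of $z_0,\dots,z_m$ vanishes on
$X_t$. For any other product, $X_t$ projects injectively to the $n$
coordinates that occur, and $|z_j|\ge|t|/C$ for $j\le m$.
\end{say}

\begin{say}[Negligible forms]\label{say3.2}
A family of forms on open subsets of the $X_t$ is {\em negligible} if,
for some $\epsilon>0$, each of its covariant derivatives has $g$-norm
$O(|t|^\epsilon)$. We write $\equiv$ for equality modulo negligible
forms. Negligible forms are preserved by $d$, by $d^c$, and by
multiplication by forms whose derivatives grow polynomially in $y$.

We put $c=1/(4n+8)$, $U_i=\{b_i>c\}\subset X_t$, and
$U_I=\bigcap_{i\in I}U_i$. For small $t$, the set $U_I$ lies in any
given neighborhood of $Y_I$. A smooth form near $Y_I$ whose pullback to
$Y_I$ vanishes is negligible on $U_I$. This is because it belongs
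locally to the ideal generated by $z_i$, $\bar z_i$,
$dz_i=z_i\,d\log z_i$, and $d\bar z_i$ for $i\in I$, and
$|z_i|\le C|t|^c$ on $U_I$.

At each point, all but at most $n+1$ of the $b_i$ are $O(1/y)$. Hence
$\max b_i\ge4c$ for small $t$. We fix a smooth convex function
$\chi\ge0$ on $\R$ with $\chi=0$ on $(-\infty,2c]$ and $\chi'\ge1$ on
$[4c,\infty)$. Then $\beta_i=\chi(b_i)/\sum_j\chi(b_j)$ is a partition
of unity subordinate to $\{U_i\}$, with bounded derivatives.
\end{say}

\begin{lem}\label{lem3.3}
Assume that $h^{2,0}(X_t)=0$. Then every negligible $(n-2,n)$-form $A$
on $X_t$ is $\dbar B$ for a negligible $(n-2,n-1)$-form $B$.
\end{lem}

\begin{proof}
It is enough to prove, for small $t$ and all $(2,0)$-forms $\sigma$,
\begin{equation}\label{eq-gap}
\|\sigma\|_{L^2(g)}\le Cy^{n+1}\|\dbar\sigma\|_{L^2(g)} .
\end{equation}
Indeed, the Hodge star then shows that the $\dbar$-Laplacian $\Box$ on
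$(n-2,n)$-forms has an inverse of norm $O(y^{2n+2})$. The form
$B=\dbar^*\Box^{-1}A$ satisfies $\dbar B=A$, and it is negligible by
\eqref{eq-vol} and interior elliptic estimates.

Take concentric polydiscs
$W''_\alpha\Subset W'_\alpha\Subset W_\alpha$ as in \ref{say3.1} such
that the $W''_\alpha$ cover $Y$. On the Stein manifold
$X_t\cap W_\alpha$, the function
\[
\sum_{j\le m}(\log|z_j|/y)^2+\sum_{j>m}|z_j|^2
\]
is bounded, and its Levi form is at least $1/(Cy^2)$ times
\eqref{eq-flat}. H\"ormander's estimate
\cite[Chapter VIII]{demailly} gives $u_\alpha$ with
$\dbar u_\alpha=\dbar\sigma$ and $\|u_\alpha\|\le Cy\|\dbar\sigma\|$.
The forms $\sigma_\alpha=\sigma-u_\alpha$ are holomorphic. By the mean
value inequality, $|\sigma_\alpha-\sigma_\beta|\le Cy\|\dbar\sigma\|$
on $X_t\cap W'_\alpha\cap W'_\beta$. By \eqref{eq-vol}, it remains to
show that holomorphic $2$-forms $\sigma_\alpha$ satisfy
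\[
\max_\alpha\sup_{X_t\cap W''_\alpha}|\sigma_\alpha|\le
C\max_{\alpha,\beta}\sup_{X_t\cap W'_\alpha\cap W'_\beta}
|\sigma_\alpha-\sigma_\beta| .
\]

Suppose that this fails along a sequence $t\to0$. We may assume that
the left side is $1$ and that the differences tend to zero. Then
$|\sigma_\alpha|\le2$ on $X_t\cap W'_\alpha$. The Laurent series of a
holomorphic function on $X_t\cap W'_\alpha$ can be written as
$\sum c_\nu z^\nu$, where $\nu\in\Z_{\ge0}^{n+1}$ and
$\min_{j\le m}\nu_j=0$. For small $t$, each such monomial has the same
supremum on $X_t\cap W'_\alpha$ as on $W'_\alpha$. By Cauchy's
inequalities, $\sigma_\alpha$ therefore extends to a section of
$\Omega^2_{X/\Delta}(\log Y)$ on $W'_\alpha$ with locally uniform
bounds. By Montel's theorem, a subsequence converges. The limits agree
on the overlaps in $Y$ and define a nonzero section of
$\Omega^2_{X/\Delta}(\log Y)|_Y$. This contradicts Theorem
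\ref{thm-st}.
\end{proof}

\section{Proof of Theorem \ref{thm1.6}}\label{sec4}

We use the notation of \ref{say2.5} and Section \ref{sec3}. Positivity
will be measured by the metric
\[
\lambda=\omega_X+y^{-3/2}\Lambda
\]
on $X_t$, and $O_\lambda(\cdot)$ refers to its pointwise norm. A
negligible form is $O_\lambda(y^{-1})$.

\begin{proof}[Proof of Theorem \ref{thm1.6}]
We construct $\Phi_t$ in Steps \ref{st1}--\ref{st4}. We prove (i) in
Step \ref{st5} and (ii) in Step \ref{st6}.

\begin{step}\label{st1}
In this step, we define the potentials with logarithmic poles.

For each component $\tau$ of each $Y_{ijk}$, we choose a polydisc
centered at a point of $\tau$, with coordinates $(z_i,z_j,z_k,w)$ and
$f=z_iz_jz_k$. We arrange that these polydiscs have disjoint closures
and that each closure meets only the three components of $Y$
concerned. Let $\nu_\tau$ be a real form of top degree in $w$ with
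compact support and integral $1$. Let $\vartheta$ be a cutoff function
of one complex variable with small support, equal to $1$ near $0$. For
$a\in\mathcal C$ we put, near $Y_{ij}$ and outside $Y$,
\[
G_{ij}(a)=-\sum_{k\ne i,j}\ \sum_{\tau\subset Y_{ijk}}
a_{ijk}(\tau)\,\vartheta(z_k)\log|z_k|^2\;\nu_\tau .
\]
Then $dd^cG_{ij}(a)$ extends to a smooth form near $Y_{ij}$, which
vanishes near the triple locus. We always mean this smooth form. By
the Poincar\'e--Lelong formula and the equation $z_iz_jz_k=t$, we have
\begin{align}
\int_e dd^cG_{ij}(a)&=(\mathsf ba)_{ij}(e),\label{eq-G1}\\
G_{ij}(a)+G_{jk}(a)+G_{ki}(a)&=y\sum_{\tau\subset Y_{ijk}}
a_{ijk}(\tau)\nu_\tau\quad\text{on }U_{ijk}.\label{eq-G2}
\end{align}
\end{step}

\begin{step}\label{st2}
In this step, we find, for large $y$, an element $a\in\mathcal C$ and
an alternating family of smooth real $(n-2,n-2)$-forms $\psi'_{ij}$ on
the $Y_{ij}$ such that
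\begin{align}
dd^c\psi'_{ij}+y^{-1}dd^cG_{ij}(a)&=\Phi_j-\Phi_i
&&\text{on }Y_{ij},\label{eq-p1}\\
\psi'_{ij}+\psi'_{jk}+\psi'_{ki}+a_{ijk}(\tau)\nu_\tau&=0
&&\text{on each }\tau\subset Y_{ijk}.\label{eq-p2}
\end{align}
These data stay in a bounded subset of a fixed finite-dimensional
space.

The manifold $Y_{ij}$ is K\"ahler of dimension $n-1$, and the $\Phi_i$
match. Hence $\Phi_j-\Phi_i=dd^c\psi^0_{ij}$ on $Y_{ij}$ for some
$\psi^0$. For $a\in\ker\mathsf b$, equation \eqref{eq-G1} similarly
gives $\psi^1(a)$, linear in $a$, with
$dd^c\psi^1_{ij}(a)=-dd^cG_{ij}(a)$ on $Y_{ij}$. So
$\psi'=\psi^0+h+y^{-1}\psi^1(a)$ satisfies \eqref{eq-p1} for all
$(h,a)\in\mathcal H\oplus\ker\mathsf b$. The integrated form of
\eqref{eq-p2} is
\[
o(h)+a+y^{-1}o(\psi^1(a))=-o(\psi^0).
\]
The map $(h,a)\mapsto o(h)+a$ is surjective by Lemma \ref{lem2.6}.
Hence this equation has bounded solutions for large $y$.

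For such a solution and $i<j<k$, the left side of \eqref{eq-p2} is an
exact real form of top degree on $\tau$. We write it as
$\dbar v+\partial\bar v$ with $v$ of type $(n-2,n-3)$. We extend $v$ to
a small neighborhood of $\tau$ in $Y_{ij}$ by a partition of unity,
taking it independent of $z_k$ in coordinates adapted to $Y$. Each
local extension contains the differentials of all holomorphic
coordinates of $\tau$. Therefore the extension $\tilde v$ pulls back
to zero on every other component of the triple locus in $Y_{ij}$.
Subtracting $\dbar\tilde v+\partial\bar{\tilde v}$ from $\psi'_{ij}$
preserves \eqref{eq-p1}, gives \eqref{eq-p2} on $\tau$, and changes
nothing on the other triple components. We do this for every $\tau$.
All choices can be made linearly, which gives the boundedness.
\end{step}

\begin{step}\label{st3}
In this step, we construct a closed real $(2n-2)$-form $\Omega$ on
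$X_t$ which is of type $(n-1,n-1)$ modulo negligible forms and
satisfies
\begin{equation}\label{eq-main}
\Omega=\sum_k\beta_k\hat\sigma_k^{\,n-1}+O_\lambda(y^{-1/4}).
\end{equation}
Here $\hat\sigma_k$ is a Hermitian metric on $X$ such that
$\hat\sigma_k^{\,n-1}$ pulls back to $\Phi_k$.

Let $\tilde\Phi_i$ be the pullback of $\Phi_i$ by a smooth retraction
of a tubular neighborhood of $Y_i$. It is closed, and
$\tilde\Phi_i\equiv\hat\sigma_i^{\,n-1}$ on $U_i$. We extend
$\psi'_{ij}$ linearly to a real $(n-2,n-2)$-form $\tilde\psi_{ij}$ on
$X$. We put $\psi_{ij}=\tilde\psi_{ij}+y^{-1}G_{ij}(a)$ and
$\psi_{ii}=0$.

By \eqref{eq-p1}, the form $\tilde\Phi_j-\tilde\Phi_i-dd^c\psi_{ij}$ is
smooth and closed near $Y_{ij}$, with zero pullback to $Y_{ij}$. By the
relative Poincar\'e lemma, it equals $d\epsilon_{ij}$, where
$\epsilon_{ij}$ also has zero pullback. By \eqref{eq-G2}, on $U_{ijk}$
the form $\psi_{ij}+\psi_{jk}+\psi_{ki}$ is the restriction of the
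smooth form
\[
\rho_{ijk}=(\delta\tilde\psi)_{ijk}+\sum_\tau a_{ijk}(\tau)\nu_\tau .
\]
It has zero pullback to $Y_{ijk}$ by \eqref{eq-p2}. We have
$\delta\rho=0$ near the quadruple locus, where the $\nu_\tau$ vanish.

On $U_i$ we define the closed form
\[
\Psi_i=\tilde\Phi_i+dd^c\Bigl(\sum_k\beta_k\psi_{ik}\Bigr).
\]
Since $\psi_{jk}-\psi_{ik}=\rho_{ijk}-\psi_{ij}$, we get
\[
\Psi_j-\Psi_i=d\epsilon^1_{ij},\qquad
\epsilon^1_{ij}:=\epsilon_{ij}+d^c\Bigl(\sum_k\beta_k\rho_{ijk}\Bigr),
\qquad\delta\epsilon^1=\delta\epsilon+d^c\rho .
\]
The form $(\delta\epsilon+d^c\rho)_{ijk}$ is smooth and closed near
$Y_{ijk}$, with zero pullback. So it equals $d\epsilon^2_{ijk}$, where
$\epsilon^2_{ijk}$ has zero pullback. Repeating this, we get \v Cech
$p$-cochains $\epsilon^p$ with $\delta\epsilon^p=d\epsilon^{p+1}$ for
$1\le p<n$. We have $\delta\epsilon^n=0$ because no $n+2$ components
meet. All the $\epsilon^p$ are negligible by \ref{say3.2}.

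Using the $\beta_i$, we write $\epsilon^n=\delta\zeta$ with $\zeta$
negligible, and we replace $\epsilon^{n-1}$ by the \v Cech cocycle
$\epsilon^{n-1}-d\zeta$. Descending in this way, we get negligible
forms $\zeta_i$ such that the $\Psi_i-d\zeta_i$ agree on the overlaps.
They define $\Omega$.

Finally, $d\beta_k$ and $d^c\beta_k$ are $O_\lambda(y^{-1/4})$, and
$dd^c\beta_k=O_\lambda(y^{-1/2})$. The forms $\psi_{ik}$, $d\psi_{ik}$,
and $d^c\psi_{ik}$ are $O_\lambda(1)$. Hence
\[
\Psi_i=\tilde\Phi_i+\sum_k\beta_k\,dd^c\psi_{ik}+O_\lambda(y^{-1/4})
=\sum_k\beta_k\tilde\Phi_k+O_\lambda(y^{-1/4}),
\]
which gives \eqref{eq-main}.
\end{step}

\begin{step}\label{st4}
In this step, we make the form positive and of pure type.

Choose a K\"ahler form on $Y_i$. Extend it to a closed real $2$-form
$\tilde\omega_i$ near $Y_i$ and to a Hermitian metric $\hat\omega_i$ on
$X$. Then $\tilde\omega_i\equiv\hat\omega_i$ on $U_i$. We put
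\[
x_i=b_i+\frac c4\sum_jb_j^2,\qquad
\kappa_i=y^{1/2}dd^c\chi(x_i),\qquad
P_i=(\tilde\omega_i+\kappa_i)^{n-1}-\tilde\omega_i^{\,n-1}.
\]
Since $\sum b_j^2\le2$ for small $t$, the form $P_i$ has compact
support in $U_i$. It is closed, and it is of type $(n-1,n-1)$ modulo
negligible forms. We have
$\kappa_i=\kappa_i^++O_\lambda(y^{-1/2})$, where
\[
\kappa_i^+=y^{1/2}\chi''(x_i)\,dx_i\wedge d^cx_i
+\frac c2\chi'(x_i)\,y^{-3/2}\Lambda,\qquad 0\le\kappa_i^+\le C\lambda.
\]
Therefore
\[
\Omega+\sum_iP_i=\sum_k\beta_k\hat\sigma_k^{\,n-1}
+\sum_i\bigl((\hat\omega_i+\kappa_i^+)^{n-1}-\hat\omega_i^{\,n-1}\bigr)
+O_\lambda(y^{-1/4}).
\]
Each term of the second sum on the right is semipositive. The first
sum is at least $c_1\hat\omega_i^{\,n-1}$ for every $i$, with a
constant $0<c_1\le1$. At a given point, take $i$ with $b_i\ge4c$. The
two sums together are then at least
$c_1(\hat\omega_i+\frac c2y^{-3/2}\Lambda)^{n-1}$.

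The $(n-2,n)$-component of $\Omega+\sum P_i$ is negligible. By Lemma
\ref{lem3.3}, it equals $\dbar B$ with $B$ negligible. Hence
\[
\Phi_t:=\Omega+\sum_iP_i-dB-d\bar B
\]
is closed, real, and of type $(n-1,n-1)$. For small $t$, we have
\begin{equation}\label{eq-two}
C^{-1}\lambda^{n-1}\le\Phi_t\le C\lambda^{n-1}.
\end{equation}
Thus $\Phi_t$ is a balanced form.
\end{step}

\begin{step}\label{st5}
In this step, we prove (i).

Put $Y_i^\circ=Y_i\setminus\Sing Y$. Near a compact subset of
$Y_i^\circ$, the form $\Lambda$ is bounded on $X_t$. For small $t$, we
also have $\beta_i=1$, $\kappa_i=O(y^{-1/2})$, and $P_j=0$ for $j\ne i$
there. Hence $\Phi_t\to\Phi_i$ locally uniformly on $Y_i^\circ$, in
local product coordinates for $f$.

By \eqref{eq-vol} and \eqref{eq-two}, every open set $W\subset X$
satisfies
\begin{equation}\label{eq-mass}
\int_{X_t\cap W}\omega_X\wedge\Phi_t\le
C\int_{X_t\cap W}\omega_X^n+O(y^{-1/2}).
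\end{equation}
The currents $[X_t]$ converge to $[Y]$. So the upper limit of
\eqref{eq-mass} is as small as we like when $W$ is a small neighborhood
of $\Sing Y$. These two facts give (i).
\end{step}

\begin{step}\label{st6}
In this step, we prove (ii).

Fix a Hermitian metric on $\cE$ over $X$. Let $t_k\to0$, and let
$\cF_k\subset\cE|_{X_{t_k}}$ be saturated subsheaves of rank $r$ whose
degrees converge to the left side of (ii). We may assume that the
degrees are bounded below. By \eqref{eq-cw} and (i), the projections
$\pi_k$ onto $\cF_k$ have bounded $\|\dbar\pi_k\|_{\Phi_{t_k}}$.

The $\pi_k$ are bounded and self-adjoint. By Step \ref{st5}, a
subsequence converges on each $Y_i^\circ$, weakly in
$W^{1,2}_{\mathrm{loc}}$ and strongly in $L^2_{\mathrm{loc}}$, to some
$\pi^i$. We have $\pi^i=(\pi^i)^*=(\pi^i)^2$, $\tr\pi^i=r$, and
$(1-\pi^i)\dbar\pi^i=0$. Moreover,
\[
\sum_i\|\dbar\pi^i\|^2_{\Phi_i}\le
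\liminf_k\|\dbar\pi_k\|^2_{\Phi_{t_k}},
\]
where the norms on the left are taken over the $Y_i^\circ$. A divisor
has capacity zero and $\pi^i$ is bounded, so $\pi^i$ is of class
$W^{1,2}$ on $Y_i$. By Theorem \ref{thm-uy}, it is the projection onto
a saturated subsheaf $\cF^i\subset\cE|_{Y_i}$ of rank $r$.

The form $\Theta$ is smooth on $X$. Hence Step \ref{st5} gives
\[
\int_{X_{t_k}}\tr(\pi_k\Theta)\wedge\Phi_{t_k}\longrightarrow
\sum_i\int_{Y_i}\tr(\pi^i\Theta)\wedge\Phi_i .
\]
By \eqref{eq-cw}, we obtain
$\lim_k\deg_{\Phi_{t_k}}\cF_k\le\sum_i\deg_{\Phi_i}\cF^i$.
\end{step}
This proves Theorem \ref{thm1.6}.
\end{proof}

We will apply Theorem \ref{thm1.6} to the bundle
$\mathcal T:=\Omega^1_{X/\Delta}(\log Y)^\vee$. It satisfies
\[
\mathcal T|_{X_t}=T_{X_t},\qquad
\mathcal T|_{Y_i}\simeq T_{Y_i}(-\log D_i),\qquad
D_i:=\sum_{j\ne i}Y_{ij}.
\]

\section{Proof of Theorem \ref{thm1.4}}\label{sec5}

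The idea is to use several balanced forms at once. This forces a
destabilizing subsheaf to have trivial determinant.

\begin{proof}[Proof of Theorem \ref{thm1.4}]
Suppose first that $Y$ has no triple points. The first cohomology of
its dual graph is $\Gr^W_0H^1_{\lim}$, which vanishes because
$h^{0,1}(X_t)=0$. So the graph is a tree, and K\"ahler forms on the
$Y_i$ can be rescaled so that their $(n-1)$-st powers match.

In general, let $(\Phi^0_i)$ be matching balanced forms. By Lemma
\ref{lem2.7}, there are classes $u_1,\dots,u_m\in H^{2n-2}(X,\R)$ which
restrict to a basis of $H^{2n-2}(X_t,\R)$ and to classes of type
$(n-1,n-1)$ on every $Y_i$. Represent $u_a|_{Y_i}$ by a closed real
$(n-1,n-1)$-form $\Xi^a_i$. For a small $\epsilon>0$, the forms
$\Phi^a_i=\Phi^0_i+\epsilon\Xi^a_i$ are matching balanced forms for
each $a$. Let $\Phi^0_t,\dots,\Phi^m_t$ be given by Theorem
\ref{thm1.6}. We show that $T_{X_t}$ is stable with respect to
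$\sum_a\Phi^a_t$ for small $t$.

By Lemma \ref{lem2.7}, restriction identifies every $H^2(X_t,\R)$,
together with its integral lattice, with one fixed quotient $Q$ of
$H^2(X,\R)$. Integration against $\Phi^a_t$ is a linear form $\ell^a_t$
on $Q$. By Theorem \ref{thm1.6} (i), it converges to a linear form
$\ell^a$, and
\[
(\ell^a-\ell^0)(\xi)=\epsilon\sum_i\int_{Y_i}\xi\wedge u_a
=\epsilon\int_{X_t}\xi\wedge u_a .
\]
By Poincar\'e duality, the $\ell^a$ span $Q^*$.

We have $K_{Y_i}+D_i\sim0$. So $m_r(\mathcal T|_{Y_i},\Phi^a_i)\le0$
for all $i$, $a$, and $r$ by Theorem \ref{thm-cp}. Suppose that
$t_k\to0$ and that $\cF_k\subset T_{X_{t_k}}$ is a saturated subsheaf
of rank $0<r<n$ with $\sum_a\ell^a_{t_k}(c_1(\cF_k))\ge0$. Each summand
has nonpositive upper limit by Theorem \ref{thm1.6} (ii). Hence each
summand tends to zero, and so $c_1(\cF_k)\to0$ in $Q$. These classes
are integral, so they vanish for large $k$. Since $X_{t_k}$ is simply
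connected and $H^1(X_{t_k},\cO)=0$, the line bundle $\det\cF_k$ is then
trivial. The inclusion
\[
\det\cF_k\subset\textstyle\bigwedge^rT_{X_{t_k}}\simeq
\Omega^{n-r}_{X_{t_k}}
\]
gives a nonzero holomorphic $(n-r)$-form. This is a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm1.1} and \ref{thm1.2}}\label{sec6}

We will put almost all of the weight on one component of a semistable
model. The following lemma provides the curve classes for this.

\begin{lem}\label{lem6.1}
Let $M\to V$ be a projective bimeromorphic morphism from a projective
manifold onto a normal space. Let $E_1,\dots,E_l$ be its exceptional
prime divisors, and let $S\subset N^1(M)_\R$ be their span.
\begin{itemize}
\item[(i)] For any positive real numbers $d_1,\dots,d_l$, there is a
balanced form $\Phi$ on $M$ with $\int_{E_j}\Phi=d_j$ for every $j$.
\item[(ii)] There is a linear form $\alpha$ on $N^1(M)_\R$ which is
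integral on line bundles, vanishes on $S$, and is positive on every
pseudo-effective class outside $S$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal M$ be the closed cone generated by the classes of prime
divisors other than the $E_j$. If $\sum a_jE_j$ has its class in
$\mathcal M$, then it is nonnegative on the very general contracted
curves in each $E_j$. So all $a_j\le0$ by the negativity lemma
\cite[Lemma 3.3]{birkar}, which we apply \'etale locally on the
algebraic space $V$. Since the class is pseudo-effective, all $a_j=0$.
Thus the $E_j$ are numerically independent and $\mathcal M\cap S=0$.

The pseudo-effective cone is $\mathcal M+\sum\R_{\ge0}E_j$. Indeed,
this sum is closed, because both summands are closed subcones of a
closed cone containing no line. Hence the pseudo-effective classes in
$S$ are exactly the effective combinations of the $E_j$. By Theorem
\ref{thm-wn} and duality, the open convex cone
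$\{(\int_{E_j}\Phi)_j\}\subset\R^l$ is the open positive orthant. This
is (i).

Since $\mathcal M\cap S=0$, the image of $\mathcal M$ in $N^1(M)_\R/S$
is a closed cone containing no line. It is also the image of the
pseudo-effective cone. A sufficiently divisible rational linear form
which is positive on its nonzero elements gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
We verify the hypotheses of Theorem \ref{thm1.6} on a suitable model
and then choose the balanced forms.

\setcounter{step}{0}
\begin{step}
In this step, we show that $K_{V_t}$ is trivial and $h^{2,0}(V_t)=0$
for small $t\neq 0$.

Since $H^1(V,\omega_V)=H^1(V,\cO_V)=0$, a nowhere vanishing section of
$\omega_V$ extends to a section of $\omega_{\mathcal V/\Delta}$. This
gives the first claim.

The top direct image $R^n\varphi_*\Omega^{n-2}_{\mathcal V/\Delta}$
commutes with base change. The dual of its fiber at $0$ is
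\[
\mathrm{Hom}(\Omega^{n-2}_V,\omega_V)=H^0(V_{\mathrm{reg}},\Omega^2),
\]
which vanishes by (b). So the direct image is zero near $0$, and Serre
duality on $V_t$ gives the second claim.
\end{step}

\begin{step}
In this step, we construct the model.

By Hironaka's Chow lemma \cite{hironaka}, a finite sequence of blow-ups
of $V$ with centers over $\Sigma$ dominates $\widetilde V$. We blow up
the same centers in $\mathcal V$, and then the inverse image of
$\Sigma$. After that, we apply resolution of singularities and
semistable reduction \cite{kkms}. We get $f\colon X\to\Delta$ with $X$
smooth and with a reduced simple normal crossing fiber $Y$, together
with a projective morphism from $X$ to a finite base change of
$\mathcal V$. This morphism is an isomorphism outside $\Sigma$.

Let $Y_1$ be the strict transform of $V$. The inverse image of $\Sigma$
is $Y':=\bigcup_{i>1}Y_i$. The manifold $Y_1$ is projective over
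$\widetilde V$, and $Y'$ is projective over $\Sigma$. So both are
projective by (a), and $f$ is a semistable degeneration. The components
$E_j$ of $D_1$ are exactly the exceptional divisors of $Y_1\to V$, and
$Y_1\setminus D_1=U$. Since $V$ has canonical singularities,
$K_{Y_1}+D_1$ is effective and $H^1(Y_1,\cO_{Y_1})=0$.
\end{step}

\begin{step}
In this step, we choose the balanced forms and prove stability.

Let $H$ be an ample line bundle on $Y'$. For $i>1$, let $\Phi_i$ be the
$(n-1)$-st power of a K\"ahler form in $c_1(H|_{Y_i})$. By Lemma
\ref{lem6.1} (i), there is a balanced form $\Phi'$ on $Y_1$ with
$\int_{E_j}\Phi'=H^{n-1}\cdot E_j$ for every $j$. Take $\alpha$ as in
Lemma \ref{lem6.1} (ii). For any $R>0$, Theorem \ref{thm-wn} gives a
balanced form $\Phi_1$ on $Y_1$ which induces $[\Phi']+R\alpha$ on
$N^1(Y_1)_\R$. The forms $\Phi_i$ match because $\alpha(E_j)=0$.

Let $\cF\subset\mathcal T|_{Y_1}$ be a saturated subsheaf of rank
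$0<r<n$. Then $L=(\det\cF)^{-1}$ is pseudo-effective by Theorem
\ref{thm-cp}. Suppose that $\alpha(L)=0$. Then $L$ is numerically a
rational combination of the $E_j$. Since $H^1(Y_1,\cO_{Y_1})=0$, the
bundle $L|_U$ is torsion. The inclusion
$\det\cF|_U\subset\bigwedge^rT_U\simeq\Omega^{n-r}_U$ then contradicts
(b). So $\alpha(L)\ge1$, and
\[
m_r(\mathcal T|_{Y_1},\Phi_1)\le m_r(\mathcal T|_{Y_1},\Phi')-R .
\]
For large $R$, the sum $\sum_im_r(\mathcal T|_{Y_i},\Phi_i)$ is
therefore negative for all $0<r<n$. By Theorem \ref{thm1.6} (ii), the
bundle $T_{X_t}$, which has degree zero, is stable with respect to
$\Phi_t$ for small $t\neq0$. The $X_t$ run through all the fibers of
$\varphi$ close to $V$.
\end{step}
This proves Theorem \ref{thm1.2}.
\end{proof}

In dimension three, condition (b) can fail only when $V$ is projective.
This gives the main theorem.

\begin{proof}[Proof of Theorem \ref{thm1.1}]
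By Serre duality, $H^2(V,\cO_V)=0$. If $V$ is projective, then an ample
line bundle extends to $\mathcal V$. So $V_t$ is projective with
trivial canonical bundle for small $t$, and we take a Ricci-flat
K\"ahler metric \cite{yau} for both $\omega_t$ and $H_t$.

Assume from now on that $V$ is not projective. Take any resolution of
$V$ by a projective manifold, and let $\Sigma$ be the set over which it
is not an isomorphism. Then $\dim\Sigma\le1$, so condition (a) of
Theorem \ref{thm1.2} holds. By that theorem and \cite{ly}, it is enough
to verify (b).

Suppose that (b) fails. Then a finite \'etale cover of $U$ carries a
nonzero holomorphic $1$-form or $2$-form. This cover extends to a
finite cover $V'\to V$ with $V'$ normal. The threefold $V'$ is
Moishezon, with canonical singularities and $\omega_{V'}\simeq\cO_{V'}$.
Holomorphic forms on its smooth locus extend to any resolution
\cite{ks}. Since $h^1(\cO_{V'})=h^2(\cO_{V'})$, the Albanese variety
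$A$ of $V'$ has positive dimension. The Albanese map is a morphism on
$V'$ because the singularities are rational.

Let $Z$ be a projective minimal model of $V'$. Its Kodaira dimension is
zero, so $K_Z\sim_{\mathbb Q}0$ by abundance for threefolds
\cite{kollar}. By \cite[Theorem 8.3]{kawamata}, there is an isogeny
$A'\to A$ with $Z\times_AA'\simeq F\times A'$. The space
$V'':=V'\times_AA'$ is bimeromorphic to $F\times A'$ over $A'$.

Contracting the volume form with the translation vector fields of
$F\times A'$ gives $2$-forms, which extend to any resolution. Hence the
translation fields are holomorphic on the smooth locus of $V''$, and so
on the normal space $V''$. Their flows preserve the graph of the
bimeromorphic map. They therefore define an action of $A'$ on $V''$
which covers the translations of $A'$. Thus $V''\simeq F'\times A'$,
where $F'$ is Moishezon of dimension at most two with canonical
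singularities. Such an $F'$ is projective (see \cite{artin}), so $V''$
is projective. The norm of an ample line bundle under the finite
morphism $V''\to V$ is ample. This contradicts the assumption that $V$
is not projective.
\end{proof}

\end{document}
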